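\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{\bfseries Universal waiting times for level-set convexity and log-concavity\\ in the multidimensional Fisher--KPP equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal waiting time for convexity of the level sets of solutions to $u_t=\Delta u+f(t,u)$ in $\R^N$, where $f$ is concave in $u$ and $f(t,0)=0$. If the initial datum is nonnegative and its support has diameter $D$, then all superlevel sets are convex for $t\ge D^2/8$. For $t>D^2/8$ there is a single critical point, and all level sets below the maximum have positive principal curvatures. This time depends neither on the dimension, nor on the reaction, nor on the size or shape of the datum. It is optimal for every such $f$, and concavity cannot be dropped. For a class of reactions containing $u-u^2$, we also prove that $D_x^2\log u$ is negative definite on $\R^N$ for all $t\ge71D^2$. No large-time asymptotics are used. The main tool is a second-order reflection principle: on every line, the solution is a lower envelope of nonnegative combinations of a constant and two heat kernels.
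\end{abstract}

\section{Introduction}

\subsection{Eventual convexity and the waiting-time question}

Let $N\ge1$ and consider the problem
\begin{equation}\label{eq:main}
u_t=\Delta u+f(t,u),\qquad t>0,\quad x\in\R^N,\qquad u(0,x)=u_0(x).
\end{equation}
We assume that
\begin{equation}\label{eq:data}
u_0\in L^\infty(\R^N),\qquad u_0\ge0,\qquad u_0\not\equiv0,\qquad D:=\diam(\supp u_0)<\infty.
\end{equation}
The reaction $f$ is $C^1$ on $[0,\infty)^2$ and smooth where $u>0$, and
\begin{equation}\label{eq:F}
f(t,0)=0,\qquad f(t,\cdot)\ \text{is concave}\qquad(t\ge0).
\end{equation}
The basic example is the reaction $u-u^2$ of Fisher \cite{Fisher} and Kolmogorov, Petrovskii and Piskunov \cite{KPP}. Other examples are $u-u^p$, the absorption $-u^p$, and $r(t)u-k(t)u^p$, with $p>1$ and $k\ge0$.

For the Fisher--KPP equation the position of the level sets at large times is well understood. The speed was found by Aronson and Weinberger \cite{AW}, the logarithmic delay by G\"artner \cite{Gartner}, and the direction-dependent constant term by Roquejoffre, Rossi and Roussier-Michon \cite{RRM}. The classical result on their shape is due to Jones \cite{Jones}: by reflection, every normal line meets the convex hull of the initial support. Rossi \cite{Rossi} deduced that the level sets lie within a bounded distance of spheres, and showed that this distance need not tend to zero. Reflection gives first-order information and does not decide convexity.

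Convexity was established recently by Liang and Zhen \cite{LZ}. For $f=u-u^2$, $N\ge2$ and smooth data, they proved that the solution is eventually strictly log-concave, and obtained curvature bounds at the front. In \cite{LZ2} they treated Stefan problems with monostable, bistable and combustion reactions. Both proofs start from sharp front asymptotics, as the earlier work of Lee and V\'azquez \cite{LV} on the porous medium equation starts from convergence to a self-similar profile. The waiting time so obtained depends on the solution and is not quantified.

For the heat equation the answer is explicit. If $P_t$ denotes the heat semigroup, then
\begin{equation}\label{eq:heatcov}
D_x^2\log P_tu_0(x)=-\frac1{2t}\id+\frac1{4t^2}\operatorname{Cov}(\pi_{t,x}),
\end{equation}
where $\pi_{t,x}$ is the probability measure proportional to $e^{-|x-y|^2/4t}u_0(y)\,dy$. The covariance is at most $(D^2/4)\id$, so $P_tu_0$ is log-concave for $t\ge D^2/8$. See \cite{LV,BGMZ} for this computation and \cite{Ishige,BP} for further linear results.

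We ask whether a bound of this kind survives the nonlinearity. There is no analogue of \eqref{eq:heatcov}, and the reaction may be arbitrarily strong on the time scale $D^2$. The classical concavity principles \cite{BL,Korevaar,GK} preserve log-concavity but do not create it. Convexity of superlevel sets is not even preserved by the heat flow when $N\ge2$ \cite{IST}.

\subsection{Main results}

Our first result is that the waiting time for convexity is exactly that of the heat equation. We orient level sets by the outward normal, so that spheres have positive curvatures.

\begin{theorem}[Sharp waiting time for convexity]\label{thm:convex}
Assume \eqref{eq:data} and \eqref{eq:F}. Then every set $\{u(t,\cdot)\ge\ell\}$ is convex for
\[
t\ge D^2/8 .
\]
If $t>D^2/8$, the only critical point of $u(t,\cdot)$ is a nondegenerate global maximum. Moreover, for $0<\ell<\max u(t,\cdot)$, the set $\{u(t,\cdot)=\ell\}$ is the smooth boundary of a convex body and all its principal curvatures are positive.
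\end{theorem}

For log-concavity we add the hypothesis
\begin{equation}\label{eq:G}
g(t,s):=e^{-s}f(t,e^s)\ \text{is concave in }s\in\R,
\end{equation}
which all the examples above satisfy.

\begin{theorem}[Universal waiting time for log-concavity]\label{thm:log}
Assume \eqref{eq:data}, \eqref{eq:F} and \eqref{eq:G}. Then
\[
D_x^2\log u(t,x)<0\qquad(t\ge71D^2,\ x\in\R^N).
\]
\end{theorem}

Both theorems rest on the following principle, which holds at all times and for systems. For $R>0$, $t>0$ and $\xi\in\R$, put
\[
K_\pm(t,\xi)=(4\pi t)^{-1/2}e^{-(\xi\mp R)^2/4t}.
\]
A \emph{model} at time $t$ is a function
\[
\xi\mapsto c+aK_-(t,\xi)+bK_+(t,\xi),\qquad a,b,c\ge0 .
\]

\begin{theorem}[Second-order reflection principle]\label{thm:reflection}
Let $u=(u_1,\dots,u_n)$ be a mild solution, with values in $[0,M]^n$, of
\[
\partial_tu_i=d_i\Delta u_i+f_i(t,u),\qquad 0<t\le S,\quad x\in\R^N,
\]
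where $d_i\ge1$. Assume that each $f_i$ is measurable in $t$, concave and uniformly Lipschitz in $u\in[0,M]^n$, and nondecreasing in $u_j$ for $j\ne i$, and that $f_i(t,0)=0$. Let $\nu$ be a unit vector such that $u(0,\cdot)$ vanishes outside the slab $\{|x\cdot\nu|\le R\}$.

Then, for all $t\in(0,S]$, $x'\perp\nu$ and $i$, the function $\xi\mapsto u_i(t,x'+\xi\nu)$ is touched from above at every point by a model at time $t$ that dominates it on all of $\R$. If $t\ge R^2/2$, its superlevel sets are intervals.
\end{theorem}

Every model is at least as large at $\xi$ as at $2R-\xi$ when $\xi\le R$, so Theorem~\ref{thm:reflection} contains the usual reflection inequality. The new information concerns second derivatives. The theorem also extends the first assertion of Theorem~\ref{thm:convex} to every component of a concave cooperative system.

Finally, neither the constant nor the concavity assumption in Theorem~\ref{thm:convex} can be removed.

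\begin{proposition}[Optimality]\label{prop:optimal}
Let $N\ge1$ and $D>0$.

\textup{(i)} For every $f$ satisfying \eqref{eq:F} and every $0<T<D^2/8$, there is a nonnegative $u_0\in C_c^\infty(\R^N)$, with support of diameter at most $D$, such that $u(T,\cdot)$ has a nonconvex superlevel set.

\textup{(ii)} Let $f_0\in C^\infty([0,\infty))$, with $f_0(0)=0$, be nonconcave. Then the same conclusion holds at $T=D^2/8$ for $f=\gamma(t)f_0(u)$, with a suitable smooth $\gamma\ge0$.
\end{proposition}

\begin{remark}
By McKean's formula \cite{McKean}, for $f=u-u^2$ and $u_0=\mathbf 1_A$, the value $u(t,x)$ is the probability that a binary branching Brownian motion started at $x$ has a particle in $A$ at time $t$. Here particles have generator $\Delta$ and branch at rate one. For every bounded open set $A\neq\emptyset$, this probability therefore has convex superlevel sets from time $(\diam A)^2/8$ on, and is log-concave from time $71(\diam A)^2$ on.
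\end{remark}

\begin{remark}
We do not claim that $71$ is optimal. The best constant in Theorem~\ref{thm:log} lies in $[1/8,71]$, and we do not know whether it equals $1/8$. Our results also do not reproduce the large-time rates for the curvatures and the Hessian in \cite{LZ}.
\end{remark}

\subsection{Proof strategy and organization}

Let $\CC_t$ be the cone of lower envelopes of models at time $t$. It is stable under composition with nonnegative, nondecreasing concave functions, and this accounts for the reaction. The central step is to show that the heat flow maps $\CC_s$ into $\CC_t$.

The cone is described by linear inequalities that bound the value at one point from below by the values at several others. When the first point moves, we show that the others can follow at no greater speed while the constraints are maintained. A maximum principle then applies. The speed bound comes from the log-convexity of $\sinh\beta r/\sinh\gamma r$, $0<\beta<\gamma$, as a function of $r^2$.

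Log-concavity requires two more steps. A two-point comparison of $\nabla\log u$ shows that $\log u$ is concave on chords that are long compared with $D$. We then assign to a chord divided into pieces of lengths $a$ and $b$ the variable $w=ab$. The weighted geometric mean of $u$ at its endpoints is a subsolution of \eqref{eq:main} with the additional diffusion $4w\,\partial_w^2$. This diffusion carries concavity from long chords to short ones in an explicit time.

The use of envelopes goes back to Alvarez, Lasry and Lions \cite{ALL}, and three-point maximum principles to Korevaar \cite{Korevaar}. The mirror variations in Section~\ref{sec:coarse} are the analytic form of reflection coupling \cite{LR}. They were used for moduli of concavity in linear problems by Andrews and Clutterbuck \cite{AC} and by Chaintron, Conforti and Eichinger \cite{CCE}. To our knowledge, the cone $\CC_t$ and the diffusion in $w$ are new.

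Section~\ref{sec:cone} introduces the cone, and Section~\ref{sec:heat} proves Theorem~\ref{thm:reflection}. Section~\ref{sec:geometry} derives Theorem~\ref{thm:convex}. Sections~\ref{sec:coarse} and~\ref{sec:log} prove Theorem~\ref{thm:log}, and Section~\ref{sec:optimal} proves Proposition~\ref{prop:optimal}.

Under \eqref{eq:data} and \eqref{eq:F}, comparison gives a global solution. On each bounded time interval it satisfies
\begin{equation}\label{eq:gauss}
C^{-1}P_tu_0\le u(t,\cdot)\le CP_tu_0 .
\end{equation}
In particular, for $t>0$, $u(t,\cdot)$ is positive and smooth and tends to zero at infinity.

\section{The cone generated by two heat kernels}\label{sec:cone}

In this section and the next, $x,y,z$ and $x_i$ are real numbers, except in the proof of Theorem~\ref{thm:reflection}. Fix $R>0$ and write
\[
\Phi(t,\xi)=\bigl(1,K_-(t,\xi),K_+(t,\xi)\bigr).
\]
The models are the functions $\theta\cdot\Phi(t,\cdot)$ with $\theta\in[0,\infty)^3$. We shall often use that
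\begin{equation}\label{eq:ratio}
K_+(t,\xi)/K_-(t,\xi)=e^{R\xi/t}\quad\text{is strictly increasing in }\xi.
\end{equation}
Let $\CC_t$ be the set of functions $v:\R\to[0,\infty)$ such that, for every $z$ and every finite family of points $x_i$ and weights $\lambda_i\ge0$,
\begin{equation}\label{eq:cone}
\sum_i\lambda_i\Phi(t,x_i)\le\Phi(t,z)\quad\Longrightarrow\quad\sum_i\lambda_iv(x_i)\le v(z).
\end{equation}
Vector inequalities are componentwise, so the first component says that $\sum_i\lambda_i\le1$. The set $\CC_t$ is a convex cone containing the models. It is closed under infima, pointwise limits and integration against nonnegative measures.

We first show that it consists exactly of the lower envelopes of models. For $v\ge0$ and $k\in[0,\infty)^3$, set
\[
F_v(k)=\sup\Bigl\{\sum_i\lambda_iv(x_i):\ \lambda_i\ge0,\ \sum_i\lambda_i\Phi(t,x_i)\le k\Bigr\}.
\]

\begin{lemma}\label{lem:dual}
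If $v\ge0$ and $F_v(\Phi(t,z))<\infty$, there is a model $\phi\ge v$ with $\phi(z)=F_v(\Phi(t,z))$. Consequently, every $v\in\CC_t$ is bounded and continuous, and for each $z$ there is a model $\phi\ge v$ with $\phi(z)=v(z)$.
\end{lemma}

\begin{proof}
The function $F_v$ is nonnegative, nondecreasing, superadditive and positively homogeneous. It is finite at the interior point $\Phi(t,z)$, hence finite and concave everywhere. Let $\theta$ be a supergradient at that point. By homogeneity, $F_v(k)\le\theta\cdot k$ for all $k$, with equality at $\Phi(t,z)$. Since $F_v\ge0$, we have $\theta\ge0$. The model $\phi=\theta\cdot\Phi(t,\cdot)$ satisfies $\phi\ge F_v\circ\Phi\ge v$.

If $v\in\CC_t$, then $v=F_v\circ\Phi$, and $F_v$ is continuous in the open octant. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:stable}
\textup{(i)} If $v_1,\dots,v_n\in\CC_t$ and $\Psi:[0,\infty)^n\to[0,\infty)$ is concave and nondecreasing, then $\Psi(v_1,\dots,v_n)\in\CC_t$.

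\textup{(ii)} If $|m|\le R$, then $\xi\mapsto e^{-(\xi-m)^2/4t}$ belongs to $\CC_t$.

\textup{(iii)} If $t'\ge t$, then $\CC_{t'}\subset\CC_t$.

\textup{(iv)} If $t\ge R^2/2$, the superlevel sets of every $v\in\CC_t$ are intervals.
\end{lemma}

\begin{proof}
For (i), write $v=(v_1,\dots,v_n)$ and assume the left side of \eqref{eq:cone}. Assign the weight $1-\sum_i\lambda_i$ to the origin of $\R^n$. Since $\Psi(0)\ge0$, concavity and monotonicity give
\[
\sum_i\lambda_i\Psi(v(x_i))\le\Psi\Bigl(\sum_i\lambda_iv(x_i)\Bigr)\le\Psi(v(z)).
\]
The function in (ii) is a multiple of $K_-^{1-s}K_+^s$, where $m=(2s-1)R$, so (i) applies. Likewise $K_\pm(t',\cdot)$ is a multiple of $K_\pm(t,\cdot)^{t/t'}$. Thus the models at time $t'$ lie in $\CC_t$, and (iii) follows from Lemma~\ref{lem:dual}.

Finally, the computation \eqref{eq:heatcov} gives
\[
\bigl(\log(aK_-+bK_+)\bigr)''\le-\frac1{2t}+\frac{R^2}{4t^2}\qquad(a,b\ge0,\ a+b>0).
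\]
If $t\ge R^2/2$, the superlevel sets of models are therefore intervals. This property passes to infima.
\end{proof}

\section{Invariance of the cone}\label{sec:heat}

We now show that the cones $\CC_t$ are compatible with the one-dimensional heat flow.

\begin{proposition}\label{prop:heat}
If $0<s<S$ and $v_0\in\CC_s$, then $P_{S-s}v_0\in\CC_S$.
\end{proposition}

The proof needs a comparison of slopes for combinations of $1$, $K_-$ and $K_+$ with three zeros.

\subsection{A three-point slope inequality}

Here the time $t$ is fixed and omitted from the notation.

\begin{lemma}\label{lem:slope}
Let $x<z<y$ and $0<\lambda<1$ satisfy
\begin{equation}\label{eq:collinear}
K_\pm(z)=\lambda K_\pm(x)+(1-\lambda)K_\pm(y).
\end{equation}
Let $\psi\not\equiv0$ be a real linear combination of $1,K_-,K_+$ that vanishes at $x,z,y$. Then $\psi'(x)$ and $\psi'(y)$ are not both zero, and
\begin{equation}\label{eq:slope}
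|\psi'(z)|\le\lambda|\psi'(x)|+(1-\lambda)|\psi'(y)|.
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi'/K_-$ has the form $a_1+a_2\xi+(a_3+a_4\xi)e^{R\xi/t}$ and is not identically zero, so it has at most three real zeros. By Rolle's theorem, two of them lie in $(x,y)$. This proves the first assertion.

By \eqref{eq:ratio}, the constant term of $\psi$ is nonzero. We may therefore assume that $\psi=\phi-1$, where $\phi=aK_-+bK_+$. We claim that $a,b>0$. Clearly one of them is positive. If $a\le0<b$, then $\phi=K_+(b+ae^{-R\xi/t})$ is strictly log-concave on the interval where it is positive, and cannot take the value $1$ three times. The case $b\le0<a$ is symmetric.

Set
\[
p=\frac{x+z}2,\qquad r_0=\frac{z-x}2,\qquad\alpha=\frac{R+p}{2t},\qquad\beta=\frac{R-p}{2t}.
\]
For $r>0$, let $\phi_r$ be the unique combination of $K_-$ and $K_+$ that equals $1$ at $p-r$ and $p+r$. Since
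\[
K_-(p+r)=K_-(p)e^{-r^2/4t-\alpha r},\qquad K_+(p+r)=K_+(p)e^{-r^2/4t+\beta r},
\]
it is given by
\begin{equation}\label{eq:phir}
\phi_r=e^{r^2/4t}\left(\frac{\sinh\beta r}{\sinh(\alpha+\beta)r}\,\frac{K_-}{K_-(p)}+\frac{\sinh\alpha r}{\sinh(\alpha+\beta)r}\,\frac{K_+}{K_+(p)}\right).
\end{equation}
We have $\phi_{r_0}=\phi$, so $\alpha,\beta>0$.

For $0<\beta<\gamma$,
\[
\frac{\sinh\beta r}{\sinh\gamma r}=\frac\beta\gamma\prod_{j\ge1}\frac{\pi^2j^2+\beta^2r^2}{\pi^2j^2+\gamma^2r^2},
\]
and each factor is log-convex as a function of $r^2$. Hence both coefficients in \eqref{eq:phir} are convex functions of $r^2$, and so is $\phi_r(y)$. This last function equals $1$ at $r=r_0$ and at $r=y-p>r_0$. Therefore $\dot\phi:=\partial_r\phi_r|_{r=r_0}$ satisfies $\dot\phi(y)\le0$.

Differentiating $\phi_r(p\pm r)=1$ gives $\dot\phi(z)=-\psi'(z)$ and $\dot\phi(x)=\psi'(x)$. Since $\dot\phi$ is a combination of $K_-$ and $K_+$, \eqref{eq:collinear} yields
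\[
-\psi'(z)=\lambda\psi'(x)+(1-\lambda)\dot\phi(y)\le\lambda\psi'(x).
\]
Applying this inequality to $\psi(-\xi)$ and the points $-y<-z<-x$ gives $\psi'(z)\le-(1-\lambda)\psi'(y)$. The two bounds imply \eqref{eq:slope}.
\end{proof}

\subsection{A maximum principle for the defining inequalities}

\begin{proof}[Proof of Proposition~\ref{prop:heat}]
The function $v_0$ is the infimum of the models above it. Let $c_*$ be the infimum of their constant terms. Then $v_0-c_*$ is again an infimum of models, and it tends to zero at infinity. We may thus assume that $v(t,\cdot)=P_{t-s}v_0$ tends to zero at infinity, uniformly for $s\le t\le S$.

Suppose that $v(S,\cdot)\notin\CC_S$. For small $\varepsilon>0$, the quantity
\[
J=\sum_i\lambda_iv(t,x_i)-v(t,z)-\varepsilon(t-s)
\]
then has a positive supremum over all configurations with $s\le t\le S$, $\lambda_i\ge0$ and $\sum_i\lambda_i\Phi(t,x_i)\le\Phi(t,z)$.

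\emph{Step 1: an extremal configuration.}
By Carath\'eodory's theorem for cones, applied to the vectors $(\Phi,v)(t,x_i)\in\R^4$, four points $x_i$ suffice. Take a maximizing sequence. If $|z|\to\infty$ along a subsequence, then $\lambda_iK_+(t,x_i)\to0$. This forces $\lambda_iv(t,x_i)\to0$ for each $i$, which is impossible. So $z$ stays bounded. Points $x_i$ that escape to infinity can be discarded, because $\lambda_i\le1$. Hence the supremum is attained. At a maximizer $t>s$, since $v_0\in\CC_s$, and we may assume that all $\lambda_i$ are positive.

Lemma~\ref{lem:dual} provides a model $\phi=\theta\cdot\Phi(t,\cdot)\ge v(t,\cdot)$ with
\[
\phi(z)=\sum_i\lambda_iv(t,x_i)\le\sum_i\lambda_i\phi(x_i)\le\phi(z).
\]
Thus $v(t,x_i)=\phi(x_i)$ for every $i$. Moreover, $\theta$ vanishes outside the set $I$ of components in which the constraint is an equality. In particular, $J$ is unchanged if we modify the weights without changing $\sum_i\lambda_i\Phi(t,x_i)$. Using Carath\'eodory's theorem again, we may assume that the vectors $\Phi(t,x_i)$ are linearly independent.

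The function $W=\theta\cdot\Phi-v$ solves the heat equation, and
\[
W(t,\cdot)\ge0,\qquad W(t,x_i)=0,\qquad W(t,z)>0.
\]
Hence $x_i\ne z$, $W_\xi(t,x_i)=0$ and $W_{\xi\xi}(t,x_i)\ge0$.

\emph{Step 2: moving the configuration.}
Let $\Phi_I$ consist of the components of $\Phi$ in $I$. We claim that there are smooth functions $\tilde\lambda_i,\tilde x_i$ of $(\tilde t,\tilde z)$, defined near $(t,z)$ and equal to $\lambda_i,x_i$ there, such that
\begin{equation}\label{eq:move}
\sum_i\tilde\lambda_i\Phi_I(\tilde t,\tilde x_i)=\Phi_I(\tilde t,\tilde z),\qquad|\partial_{\tilde z}\tilde x_i(t,z)|\le1.
\end{equation}
If the vectors $\Phi_I(t,x_i)$ span $\R^I$, we keep the points fixed and solve for the weights. This covers $|I|\le1$. If $I$ contains both kernels, these vectors cannot all be parallel, by \eqref{eq:ratio} and $x_i\ne z$. Only two cases remain.

In the first case, $I$ consists of the constant and one kernel $K_\pm$, and $K_\pm(t,x_i)=K_\pm(t,z)$ for all $i$. There is then a single point $x_1=\pm2R-z$, with weight $1$. We take $\tilde x_1=\pm2R-\tilde z$ and $\tilde\lambda_1=1$.

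In the second case, $|I|=3$ and there are two points. Then $\lambda_1+\lambda_2=1$, and $z$ lies between $x_1$ and $x_2$ by \eqref{eq:ratio}. Choose $\eta\ne0$ orthogonal to $\Phi(t,x_1)$ and $\Phi(t,x_2)$. Lemma~\ref{lem:slope} applies to $\psi=\eta\cdot\Phi(t,\cdot)$. Put $\epsilon_i=\operatorname{sign}\psi'(x_i)$ and look for $\tilde x_i=x_i+\epsilon_ir$.

The Jacobian of the equation in \eqref{eq:move} with respect to $(\tilde\lambda_1,\tilde\lambda_2,r)$ has columns
\[
\Phi(t,x_1),\qquad\Phi(t,x_2),\qquad\sum_i\lambda_i\epsilon_i\Phi_\xi(t,x_i).
\]
It is invertible, since the product of $\eta$ with the last column is $\sum_i\lambda_i|\psi'(x_i)|>0$. The implicit function theorem gives a solution. Differentiating the equation and multiplying by $\eta$, we find
\[
\partial_{\tilde z}r(t,z)=\frac{\psi'(z)}{\sum_i\lambda_i|\psi'(x_i)|}\in[-1,1].
\]
This proves the claim.

\emph{Step 3: contradiction.}
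Near $(t,z)$, the configurations in \eqref{eq:move} are admissible for $\tilde t\le t$, because the constraints outside $I$ are strict. Along them,
\[
J=W(\tilde t,\tilde z)-\sum_i\tilde\lambda_iW(\tilde t,\tilde x_i)-\varepsilon(\tilde t-s).
\]
Recall that $W$ and $W_\xi$ vanish at $(t,x_i)$. The conditions $\partial_{\tilde t}J\ge0$ and $\partial_{\tilde z}^2J\le0$ therefore read
\[
\varepsilon+\sum_i\lambda_iW_{\xi\xi}(t,x_i)\le W_{\xi\xi}(t,z)\le\sum_i\lambda_i(\partial_{\tilde z}\tilde x_i)^2W_{\xi\xi}(t,x_i).
\]
This contradicts \eqref{eq:move} and $W_{\xi\xi}(t,x_i)\ge0$.
\end{proof}

\subsection{Adding the reaction and the transverse variables}

\begin{proof}[Proof of Theorem~\ref{thm:reflection}]
Let $\CC_t^\nu$ be the set of bounded Borel functions $v$ on $\R^N$ such that $\xi\mapsto v(x'+\xi\nu)$ belongs to $\CC_t$ for every $x'\perp\nu$. The heat semigroup on $\R^N$ is the one-dimensional semigroup in $\xi$ followed by an average in $x'$. Proposition~\ref{prop:heat} and Lemma~\ref{lem:stable}(ii)--(iii) therefore give
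\begin{equation}\label{eq:semigroup}
P_{d_it}u_i(0,\cdot)\in\CC_t^\nu,\qquad P_{d_i(t-s)}\CC_s^\nu\subset\CC_t^\nu\qquad(0<s<t).
\end{equation}
Let $L$ be a Lipschitz constant for the $f_i$. For $v\in[0,\infty)^n$, define
\[
\Psi_i(t,v)=L\bar v_i+f_i(t,\bar v),\qquad\bar v_j=\min\{v_j,M\}.
\]
These functions are nonnegative, nondecreasing, concave and globally Lipschitz in $v$. The solution satisfies
\[
u_i(t)=e^{-Lt}P_{d_it}u_i(0)+\int_0^te^{-L(t-s)}P_{d_i(t-s)}\Psi_i(s,u(s))\,ds,
\]
and is the uniform limit of the Picard iterates of this equation, started from zero. By \eqref{eq:semigroup} and Lemma~\ref{lem:stable}(i), every component of every iterate belongs to $\CC_t^\nu$ at time $t$. Hence $u_i(t,\cdot)\in\CC_t^\nu$. Lemmas~\ref{lem:dual} and~\ref{lem:stable}(iv) conclude the proof.
\end{proof}

\section{Derivative inequalities and level-set geometry}\label{sec:geometry}

We return to the scalar equation and convert the touching property into pointwise inequalities. Subscripts $\nu$ denote derivatives in the direction $\nu$.

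\begin{proposition}\label{prop:pointwise}
Assume \eqref{eq:data}, \eqref{eq:F} and $\supp u_0\subset\{|x\cdot\nu|\le R\}$. Let $t>0$ and $\xi=x\cdot\nu$. Then the following hold at $(t,x)$.

\textup{(i)} $-2t\,u_\nu\le(\xi+R)_+\,u$.

\textup{(ii)} If $|\xi|+R\le\sqrt{2t}$, then $u_{\nu\nu}\le0$.

\textup{(iii)} If $\xi^2>R^2-2t$ and $u_\nu=0$, then $u_{\nu\nu}<0$.

\textup{(iv)} If $\xi>R$, then $u_\nu<0$.
\end{proposition}

\begin{proof}
Let $\phi=c+aK_-+bK_+$ be a touching model at the given point. Then $u=\phi$, $u_\nu=\phi'$ and $u_{\nu\nu}\le\phi''$. The identity
\[
-2t\phi'=a(\xi+R)K_-+b(\xi-R)K_+
\]
gives (i). For $\beta\in\R$, we have
\begin{equation}\label{eq:beta}
4t^2\,\frac{K_\pm''+\beta K_\pm'}{K_\pm}=(\xi\mp R)^2-2t-2t\beta(\xi\mp R).
\end{equation}
Whenever both expressions are nonpositive, $W_\beta:=u_{\nu\nu}+\beta u_\nu\le0$. The choice $\beta=0$ gives (ii).

Suppose that $\xi^2>R^2-2t$. Both expressions in \eqref{eq:beta} are then negative for an open interval of values of $\beta$. Indeed, if $|\xi|\ge R$, it suffices to take $\beta\xi$ large. If $|\xi|<R$, the condition is
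\[
\frac{R+\xi}{2t}-\frac1{R+\xi}<\beta<\frac1{R-\xi}-\frac{R-\xi}{2t},
\]
and this interval has length $2R/(R^2-\xi^2)-R/t>0$. For each such $\beta$, we have $W_\beta\le0$ in a space-time neighborhood of $(t,x)$. Moreover,
\[
(\partial_t-\Delta-f_u)W_\beta=f_{uu}u_\nu^2\le0 .
\]
If $u_\nu=0$ and $u_{\nu\nu}\ge0$ at $(t,x)$, the strong maximum principle shows that $W_\beta(t,\cdot)$ vanishes near $x$. Using two values of $\beta$, we see that $u_\nu(t,\cdot)$ vanishes near $x$.

At time $t$, the set $\{u_\nu=0,\ u_{\nu\nu}\ge0\}$ is thus both open and closed in the region $\{\xi^2>R^2-2t\}$. If it met this region, $u(t,\cdot)$ would be constant on a half-line, contrary to \eqref{eq:gauss}. This proves (iii).

Finally, (i) applied to $-\nu$ gives $u_\nu\le0$ for $\xi\ge R$. At a zero of $u_\nu$ with $\xi>R$ we would have $u_{\nu\nu}=0$, which (iii) excludes.
\end{proof}

By (iii), even before the waiting time, a level set can fail to be strictly convex in a tangent direction $\nu$ only inside the shrinking slab $(x\cdot\nu)^2\le R^2-2t$.

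\begin{proof}[Proof of Theorem~\ref{thm:convex}]
For each unit vector $\nu$, a translate of the support lies in $\{|x\cdot\nu|\le D/2\}$. Apply Theorem~\ref{thm:reflection} with $R=D/2$. For $t\ge D^2/8$, every superlevel set meets every line in an interval, and is therefore convex.

For $t>D^2/8$, Proposition~\ref{prop:pointwise}(iii) gives
\begin{equation}\label{eq:strict}
D_x^2u(t,x)[\nu,\nu]<0\qquad\text{whenever }|\nu|=1,\ \nu\cdot\nabla u(t,x)=0.
\end{equation}
Thus every critical point is a nondegenerate local maximum. Two such points would contradict the convexity of the superlevel sets on the segment joining them. The global maximum exists by \eqref{eq:gauss}, so it is the only critical point. All lower positive levels are regular and compact. Their second fundamental form $-D_x^2u/|\nabla u|$ is positive definite on the tangent space by \eqref{eq:strict}.
\end{proof}

\section{Logarithmic concavity on long chords}\label{sec:coarse}

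In this section and the next, we assume \eqref{eq:data}, \eqref{eq:F}, \eqref{eq:G} and $\supp u_0\subset\overline B_R(0)$. The function $q=\log u$ satisfies
\begin{equation}\label{eq:q}
q_t=\Delta q+|\nabla q|^2+g(t,q).
\end{equation}
By \eqref{eq:F} and \eqref{eq:G}, the derivative $g_s$ is nonpositive and nonincreasing in $s$. Our aim is the following estimate.

\begin{proposition}\label{prop:coarse}
Let $t_1=32R^2$. There is a continuous function $k\not\equiv0$ on $\R^N$, with $0\le k\le1/(64R^2)$, such that
\begin{equation}\label{eq:coarse}
q(t_1,z+s\nu)\le q(t_1,z)+k(z)\Bigl((8R-z\cdot\nu)s-\frac{s^2}2\Bigr)
\end{equation}
for all $z\in\R^N$, $s\ge0$ and $|\nu|=1$.
\end{proposition}

The reaction can flatten $q$, so no uniform positive lower bound for $k$ is available. We obtain $k$ from a monotonicity property of the ratio between $|\nabla q|$ and the distance to the support.

\subsection{A two-point comparison of logarithmic gradients}

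Write $x\preceq y$ if $|x-m|\le|y-m|$ for every $m\in\overline B_R(0)$. This is a partial order. If $x\ne y$ and $n=(y-x)/|y-x|$, then
\begin{equation}\label{eq:order}
x\preceq y\iff(x+y)\cdot n\ge2R\iff H(x,y):=|y|^2-|x|^2-2R|y-x|\ge0.
\end{equation}
In this case $K_\pm(t,x\cdot n)\ge K_\pm(t,y\cdot n)$. Theorem~\ref{thm:reflection} therefore gives
\begin{equation}\label{eq:mono}
x\preceq y\ \Longrightarrow\ q(t,x)\ge q(t,y).
\end{equation}
Proposition~\ref{prop:pointwise}(i), in all directions, gives $|\nabla q|\le(|x|+R)/(2t)$. It also gives $q_\nu(t,x)\le0$ whenever $x\cdot\nu\ge R$. By separation of convex cones and Proposition~\ref{prop:pointwise}(iv), we recover Jones's property: for $|x|>R$,
\begin{equation}\label{eq:jones}
\nabla q(t,x)=-|\nabla q(t,x)|\,\frac{x-\bar x}{|x-\bar x|}\ne0\quad\text{for some }\bar x\in\overline B_R(0).
\end{equation}

\begin{lemma}\label{lem:twopoint}
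Let $t>0$ and $x\preceq y$. Let $\nu,\nu'$ be unit vectors with $x\cdot\nu>-4R$ and $y\cdot\nu'>4R$. Then
\begin{equation}\label{eq:twopoint}
\theta_1(t,x):=\frac{-q_\nu(t,x)}{x\cdot\nu+4R}\ \le\ \theta_2(t,y):=\frac{-q_{\nu'}(t,y)}{y\cdot\nu'-4R}.
\end{equation}
\end{lemma}

\begin{proof}
For $\tau>0$, let $u^\tau$ be the solution with reaction $\mathbf 1_{\{t>\tau\}}f$. Since $\|u(\tau)-P_\tau u_0\|_\infty=O(\tau)$, we have $u^\tau\to u$ locally uniformly for $t>0$, together with the spatial gradients. It suffices to treat $u^\tau$ on an interval $[\tau,S]$, and we drop the superscript.

Theorem~\ref{thm:reflection} and the proof of Proposition~\ref{prop:pointwise} apply to this solution. Hence \eqref{eq:mono}, \eqref{eq:jones} and the gradient bound remain valid. We also have $\theta_1\le1/(2t)$ and $\theta_2>0$. At $t=\tau$, the heat-kernel formula gives $\nabla q(\tau,x)=(m(x)-x)/(2\tau)$ with $|m(x)|\le R$. Thus $\theta_1\le1/(2\tau)\le\theta_2$ at that time.

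Differentiating \eqref{eq:q}, we find
\begin{equation}\label{eq:theta}
\partial_t\theta_j=\Delta\theta_j+b_j\cdot\nabla\theta_j-2\theta_j^2+g_s(t,q)\theta_j,
\end{equation}
where
\[
b_1=2\nabla q(t,x)+\frac{2\nu}{x\cdot\nu+4R},\qquad b_2=2\nabla q(t,y)+\frac{2\nu'}{y\cdot\nu'-4R}.
\]
Put
\[
\mathcal A=\Delta_x+\Delta_y+b_1\cdot\nabla_x+b_2\cdot\nabla_y,\qquad
\Theta=e^{\Lambda t}\bigl(1+|x+4R\nu|^2+|y-4R\nu'|^2\bigr).
\]
The singular parts of the drifts contribute exactly $8e^{\Lambda t}$ to $\mathcal A\Theta$, and $\nabla q$ grows at most linearly. Hence $\Theta_t>\mathcal A\Theta$ for $\Lambda$ large.

Suppose that \eqref{eq:twopoint} fails. For small $\varepsilon>0$, the function
\[
Z=\theta_1(t,x)-\theta_2(t,y)-\varepsilon\Theta
\]
then has a positive supremum over the admissible triples $(t,x,y)$. On the set $\{Z>0\}$, the points $x,y$ are bounded and $x\cdot\nu>-R$. Also $y\cdot\nu'$ stays away from $4R$, by Proposition~\ref{prop:pointwise}(iv) and compactness. The supremum is therefore attained, at a time $t>\tau$.

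At this point $\theta_1>\theta_2>0$, and $g_s(t,q(t,x))\le g_s(t,q(t,y))\le0$ by \eqref{eq:mono}. So \eqref{eq:theta} gives $Z_t-\mathcal AZ<0$. Since $Z_t\ge0$, it remains to prove that $\mathcal AZ\le0$. This is immediate if $H(x,y)>0$. Suppose that $H(x,y)=0$, and set
\[
n=\frac{y-x}{|y-x|},\qquad m=Rn,\qquad r=|x-m|=|y-m|,
\]
where $n$ is any unit vector if $x=y$. Since $|y|>4R$, we have $r>3R$ and $|x|>2R$.

\emph{Comparison of the gradients.}
Apply \eqref{eq:jones} at both points. Writing
\[
x\cdot\nu+4R\ge(x-\bar x)\cdot\nu+3R,\qquad 0<y\cdot\nu'-4R\le(y-\bar y)\cdot\nu'-3R,
\]
we see that $|y-\bar y|>3R$ and
\[
\frac{|\nabla q(t,y)|}{|y-\bar y|-3R}\le\theta_2<\theta_1\le\frac{|\nabla q(t,x)|}{|x-\bar x|+3R}.
\]
Since $|y-\bar y|\le r+2R$ and $|x-\bar x|\ge r-2R$, it follows that
\begin{equation}\label{eq:gradratio}
|\nabla q(t,y)|<\frac{r-R}{r+R}\,|\nabla q(t,x)|.
\end{equation}
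In particular, $x\ne y$.

\emph{The first-order terms.}
As $|m-\bar x|\le2R<r$, the angle between $x-m$ and $x-\bar x$ is acute and its sine is at most $2R/r$. Hence
\[
(x-m)\cdot\frac{x-\bar x}{|x-\bar x|}\ge\sqrt{r^2-4R^2}\ge r-\frac{4R^2}r\ge r\,\frac{r-R}{r+R},
\]
where the last inequality uses $r\ge3R$. With \eqref{eq:gradratio}, this gives
\[
(x-m)\cdot\nabla q(t,x)<-r|\nabla q(t,y)|\le(y-m)\cdot\nabla q(t,y).
\]
In addition,
\[
\frac{(x-m)\cdot\nu}{x\cdot\nu+4R}<1<\frac{(y-m)\cdot\nu'}{y\cdot\nu'-4R}.
\]
Therefore
\[
b_1\cdot\nabla_xH+b_2\cdot\nabla_yH=2(y-m)\cdot b_2-2(x-m)\cdot b_1>0.
\]
The vector $(b_1,b_2)$ points into $\{H>0\}$, so $b_1\cdot\nabla_xZ+b_2\cdot\nabla_yZ\le0$.

\emph{The second-order terms.}
Move $(x,y)$ in the direction $(n,-n)$, or in a direction $(\zeta,\zeta)$ with $\zeta\perp n$. These motions preserve $n$ and $(x+y)\cdot n$, hence the relation $x\preceq y$. The corresponding second derivatives of $Z$ are nonpositive. Since $Z$ has no mixed $x,y$ derivatives, summing over an orthonormal basis gives $(\Delta_x+\Delta_y)Z\le0$.

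Thus $\mathcal AZ\le0$, a contradiction.
\end{proof}

\subsection{Integration along lines}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
We work at time $t_1$ and omit it from the notation. Define
\[
k_0(x)=\max_{|\nu|=1}\frac{(-q_\nu(x))_+}{\max\{x\cdot\nu,-R\}+4R},\qquad k(z)=\max_{x\preceq z}k_0(x).
\]
By \eqref{eq:order}, the points $x\preceq z$ are the points $z-2s(z\cdot\nu-R)_+\nu$ with $0\le s\le1$ and $|\nu|=1$. Thus $k$ is continuous. It is nondecreasing for $\preceq$ and not identically zero.

By Proposition~\ref{prop:pointwise}(i), $k\le1/(2t_1)$, and the numerator in $k_0$ vanishes when $x\cdot\nu\le-R$. Moreover,
\begin{equation}\label{eq:kgrad}
q_\nu(y)\le k(y)(4R-y\cdot\nu)\qquad(y\in\R^N,\ |\nu|=1).
\end{equation}
For $y\cdot\nu<4R$, this follows from the definition of $k_0(y)$ with the direction $-\nu$. For $y\cdot\nu>4R$, it follows from Lemma~\ref{lem:twopoint}. The remaining case follows by continuity.

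Fix $z$ and $\nu$, and set
\[
\xi_0=z\cdot\nu,\qquad y(\xi)=z+(\xi-\xi_0)\nu,\qquad Q(\xi)=q(y(\xi)),\qquad\Pi(\xi)=-\tfrac12(\xi-8R)^2 .
\]
Then \eqref{eq:coarse} is the inequality
\begin{equation}\label{eq:QPi}
Q(\xi)-Q(\xi_0)\le k(z)\bigl(\Pi(\xi)-\Pi(\xi_0)\bigr)\qquad(\xi\ge\xi_0).
\end{equation}
For $\xi\ge\xi_0$, the bound $Q'(\xi)\le k(z)\Pi'(\xi)=k(z)(8R-\xi)$ holds in each of the following cases.
\begin{itemize}
\item[(a)] If $R\le\xi\le8R$, it holds because $Q'(\xi)\le0$.
\item[(b)] If $\xi\ge8R$ and $\xi+\xi_0\ge2R$, then $z\preceq y(\xi)$. Hence $k(y(\xi))\ge k(z)$, and \eqref{eq:kgrad} applies.
\item[(c)] If $\xi\le R$ and $\xi_0<-3R$, then $y(\xi)\preceq z$. Hence $k(y(\xi))\le k(z)$, and \eqref{eq:kgrad} applies again.
\item[(d)] If $-3R\le\xi_0\le\xi\le R$, we use Proposition~\ref{prop:pointwise}(ii), by which $Q$ is concave on $[-7R,7R]$. Thus
\[
Q'(\xi)\le Q'(\xi_0)\le k(z)(4R-\xi_0)\le k(z)(8R-\xi).
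\]
\end{itemize}
If $\xi_0\ge-3R$, these cases cover all $\xi\ge\xi_0$, and integration gives \eqref{eq:QPi}.

If $\xi_0<-3R$, case (c) gives \eqref{eq:QPi} on $[\xi_0,R]$. For $R\le\xi\le2R-\xi_0$, we have $Q(\xi)\le Q(2R-\xi)$ by \eqref{eq:mono}, while $\Pi(2R-\xi)\le\Pi(\xi)$. So \eqref{eq:QPi} extends to this interval. Beyond $2R-\xi_0$, we integrate (a) and (b).
\end{proof}

\section{From long chords to whole-space log-concavity}\label{sec:log}

A \emph{chord} is a quadruple $(z,\nu,a,b)$ with $z\in\R^N$, $|\nu|=1$ and $a,b>0$. We associate with it
\[
x=z-a\nu,\qquad y=z+b\nu,\qquad\lambda=\frac b{a+b},\qquad w=ab,\qquad U=u(t,x)^\lambda u(t,y)^{1-\lambda}.
\]
Then $z=\lambda x+(1-\lambda)y$, and log-concavity means that $U\le u(t,z)$ for all chords.

Set $\rho=8R$ and $\alpha=\rho^2k$, so that $0\le\alpha\le1$. Apply \eqref{eq:coarse} in the directions $\pm\nu$, and use
\[
\lambda a=(1-\lambda)b\le\tfrac12\sqrt w,\qquad\lambda a^2+(1-\lambda)b^2=w.
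\]
At time $t_1$ we obtain
\begin{equation}\label{eq:initial}
\log\frac U{u(t_1,z)}\le k(z)\Bigl(\rho\sqrt w-\frac w2\Bigr)\le\alpha(z)\Bigl(1-\frac w{4\rho^2}\Bigr).
\end{equation}
Let $h$ be the bounded solution of the linearized equation
\[
h_t=\Delta h+f_u(t,u)h\quad(t>t_1),\qquad h(t_1,\cdot)=\alpha\,u(t_1,\cdot).
\]
Since $f(t,u)\ge uf_u(t,u)$ and $\alpha\not\equiv0$, we have $0<h\le u$ for $t>t_1$. With $\sigma=t-t_1$, define
\begin{equation}\label{eq:Gamma}
\Gamma(t,w)=e\cdot e^{-w/(4(\sigma+\rho^2))}-(e-1)\,e^{-w/(4\sigma)}-1 .
\end{equation}
Direct differentiation gives $\Gamma_t=4w\Gamma_{ww}$, and $\Gamma(t,0)=0$. For $w>0$, the function $\Gamma$ extends continuously to $t=t_1$, with $\Gamma(t_1,w)=e^{1-w/(4\rho^2)}-1$.

\begin{proposition}\label{prop:chord}
For every $t>t_1$ and every chord,
\begin{equation}\label{eq:chord}
U\le u(t,z)+h(t,z)\,\Gamma(t,w).
\end{equation}
\end{proposition}

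\subsection{A diffusion in the chord variable}

The next lemma is the subsolution property of $U$ announced in the introduction.

\begin{lemma}\label{lem:sub}
Let $V(t,z,w)$ be positive and smooth. Suppose that $U=V$ at a given time and chord, and that $U\le V$ for all nearby chords and all nearby times not later than the given one. Then, at that point,
\[
V_t\le\Delta_zV+4wV_{ww}+f(t,V).
\]
\end{lemma}

\begin{proof}
Put $p=\log V$. The function
\[
E=\lambda q(t,x)+(1-\lambda)q(t,y)-p(t,z,w)
\]
has a local maximum equal to zero. Let $\nabla'$ and $\Delta'$ act in the directions orthogonal to $\nu$. Translating the chord gives
\begin{equation}\label{eq:translate}
\lambda\nabla q(x)+(1-\lambda)\nabla q(y)=\nabla_zp,\qquad\lambda\Delta'q(x)+(1-\lambda)\Delta'q(y)\le\Delta'p.
\end{equation}
Rotating it about $z$, and using $\lambda a=(1-\lambda)b$, gives $\nabla'q(x)=\nabla'q(y)$.

We next move $x,z,y$ along their common line, which we identify with $\R$. Let $\beta$ be the value of $p_w$ at the given point. Let $\Pi$ be the polynomial of degree at most two, with $\Pi''=2\beta$, that agrees with $q$ at the given endpoints. For every chord on the line,
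\[
\lambda\Pi(x)+(1-\lambda)\Pi(y)=\Pi(z)+\beta w.
\]
Hence
\[
E=\lambda\tilde q(x)+(1-\lambda)\tilde q(y)-\tilde p(z,w),\qquad\tilde q=q-\Pi,\quad\tilde p=p-\Pi(z)-\beta w.
\]
At the given point, $\tilde q(x)=\tilde q(y)=0$ and $\tilde p_w=0$. The first-order conditions in $x$ and $y$ thus give $\tilde q'(x)=\tilde q'(y)=0$, so that $q_\nu(y)-q_\nu(x)=2\beta(a+b)$. Together with \eqref{eq:translate}, this yields
\begin{equation}\label{eq:gradsq}
\begin{aligned}
\lambda|\nabla q(x)|^2+(1-\lambda)|\nabla q(y)|^2
&=|\nabla_zp|^2+\lambda(1-\lambda)|\nabla q(y)-\nabla q(x)|^2\\
&=|\nabla_zp|^2+4wp_w^2 .
\end{aligned}
\end{equation}

For any velocities $(\dot x,\dot z,\dot y)$, the second-order condition is
\[
\lambda\tilde q''(x)\dot x^2+(1-\lambda)\tilde q''(y)\dot y^2\le\tilde p_{zz}\dot z^2+2\tilde p_{zw}\dot z\dot w+\tilde p_{ww}\dot w^2,
\]
where $\dot w=b(\dot z-\dot x)+a(\dot y-\dot z)$. We use the two choices
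\[
(\dot x,\dot z,\dot y)=\Bigl(\frac{b-a}{a+b},\,1,\,\frac{a-b}{a+b}\Bigr),\qquad
(\dot x,\dot z,\dot y)=\Bigl(-\frac{2\sqrt w}{a+b},\,0,\,\frac{2\sqrt w}{a+b}\Bigr).
\]
The first has $\dot w=0$ and the second has $\dot w=2\sqrt w$. The two values of $\dot x^2$ add up to $1$, and so do those of $\dot y^2$. When we add the two inequalities, the terms $2\beta$ cancel, leaving
\begin{equation}\label{eq:second}
\lambda q_{\nu\nu}(x)+(1-\lambda)q_{\nu\nu}(y)\le p_{\nu\nu}+4wp_{ww}.
\end{equation}

Finally, $E_t\ge0$, and \eqref{eq:G} gives $\lambda g(t,q(x))+(1-\lambda)g(t,q(y))\le g(t,p)$. Combining these facts with \eqref{eq:q} and \eqref{eq:translate}--\eqref{eq:second}, we obtain
\[
p_t\le\Delta_zp+|\nabla_zp|^2+4w(p_{ww}+p_w^2)+g(t,p).
\]
Multiplication by $V$ gives the result.
\end{proof}

\subsection{Comparison and the logarithmic Hessian}

\begin{proof}[Proof of Proposition~\ref{prop:chord}]
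Fix $S>t_1$ and put $V_0=u(t,z)+h(t,z)\Gamma(t,w)$. Since $\sigma+\rho^2\ge t$, formula \eqref{eq:Gamma} gives $\Gamma\ge e^{-w/4t}-1$. As $0\le h\le u$, it follows that
\begin{equation}\label{eq:Vlower}
V_0\ge u(t,z)\,e^{-w/4t}>0.
\end{equation}
At $t=t_1$ we have $U\le V_0$, by \eqref{eq:initial} and the inequality $e^{\alpha s}\le1+\alpha(e^s-1)$ for $0\le\alpha\le1$.

Choose $\Lambda>\max_{t_1\le t\le S}f_u(t,0)$, and suppose that
\[
\mu:=\sup e^{-\Lambda t}(U-V_0)>0,
\]
where the supremum is over $t\in[t_1,S]$ and all chords. We first show that it is attained. By \eqref{eq:gauss},
\begin{equation}\label{eq:qupper}
q(t,x)\le C(1+|x|)-\frac{|x|^2}{4t}\qquad(t_1\le t\le S).
\end{equation}
Since $\lambda|x|^2+(1-\lambda)|y|^2=|z|^2+w$, we have $U\to0$ as $|z|^2+w\to\infty$. Along a maximizing sequence we may therefore assume that $t,z,\nu,w$ converge and, by symmetry, that $a\le b$.

Suppose that $a\to0$. If $b$ stays bounded, then $w\to0$ and $U\to u(t,z)$. If $b\to\infty$, then
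\[
\lambda\to1,\qquad(1-\lambda)|y|\to0,\qquad(1-\lambda)|y|^2\to w,
\]
and \eqref{eq:qupper} gives $\limsup U\le u(t,z)e^{-w/4t}$. Both cases contradict \eqref{eq:Vlower} and $\mu>0$. Hence $a$ stays away from zero and $b$ stays bounded. The supremum is attained at a chord, and necessarily at a time $t>t_1$.

Lemma~\ref{lem:sub} applies at this point to $V=V_0+\mu e^{\Lambda t}$. On the other hand, the equations for $u$, $h$ and $\Gamma$, together with \eqref{eq:F}, give
\[
\begin{aligned}
V_t-\Delta_zV-4wV_{ww}&=f(t,u)+f_u(t,u)h\Gamma+\Lambda\mu e^{\Lambda t}\\
&>f(t,u)+f_u(t,u)(V-u)\ge f(t,V).
\end{aligned}
\]
This contradiction proves \eqref{eq:chord}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
By Jung's theorem, after a translation the support lies in $\overline B_R(0)$ with $R^2=D^2/2$. Take $a=b\to0$ in \eqref{eq:chord}. Since
\[
U=u(t,z)\bigl(1+\tfrac12q_{\nu\nu}(t,z)\,w+o(w)\bigr),
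\]
we get $q_{\nu\nu}\le2(h/u)\Gamma_w(t,0)$ for every unit vector $\nu$. By \eqref{eq:Gamma}, this reads
\[
D_x^2\log u\le-\frac hu\cdot\frac{\sigma-(e-1)\rho^2}{2\sigma(\sigma+\rho^2)}\,\id\qquad(\sigma=t-t_1>0).
\]
The right side is negative definite as soon as
\[
t>t_1+(e-1)\rho^2=(64e-32)R^2=(32e-16)D^2 .
\]
Since $32e-16<71$, the theorem follows.
\end{proof}

\section{Optimality of the waiting time and of concavity}\label{sec:optimal}

Both examples are perturbations of the heat flow of two equal point masses.

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
Put $R=D/2$, write $x=(x_1,x')$, and let $\nu$ be the first coordinate vector. Consider
\[
v(t,x)=\eta(t,x_1)\kappa(t,x'),\qquad\eta=K_-+K_+,
\]
where $\kappa$ is a positive multiple of the heat kernel of $\R^{N-1}$, or a positive constant if $N=1$. This is the heat flow of two equal point masses at $\pm R\nu$. Approximate these masses by nonnegative smooth functions $\varphi$ supported in $\overline B_R(0)$. Then $P_t\varphi\to v(t,\cdot)$ uniformly for each $t>0$. Note also that
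\begin{equation}\label{eq:eta}
\log\eta(t,x_1)=\log\eta(t,0)-\frac{x_1^2}{4t}+\log\cosh\frac{Rx_1}{2t}.
\end{equation}

(i) If $T<R^2/2$, then \eqref{eq:eta} shows that $v(T,0)<v(T,\pm r\nu)$ for some small $r>0$. The same strict inequalities hold for $P_T\varphi$, with a suitable $\varphi$. The solution $u^\varepsilon$ with datum $\varepsilon\varphi$ satisfies
\[
\varepsilon^{-1}u^\varepsilon(T,\cdot)\longrightarrow\exp\Bigl(\int_0^Tf_u(s,0)\,ds\Bigr)P_T\varphi\qquad(\varepsilon\to0).
\]
For small $\varepsilon$, it therefore has a nonconvex superlevel set at time $T$.

(ii) Let $T=R^2/2$. Choose $v_*>0$ with $f_0''(v_*)>0$, and normalize $\kappa$ so that $v(T,0)=v_*$. By \eqref{eq:eta}, we have $\partial_1^2\eta(T,0)=0$ and $\partial_1^4\eta(T,0)<0$.

Let $\delta=2(T-s)$, and let $(Z,Z')$ be a standard Gaussian vector in $\R\times\R^{N-1}$. As $\eta$ is even and solves the heat equation, Taylor's formula gives, for some $c>0$,
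\[
\eta(s,\sqrt\delta Z)-\eta(T,0)=-c\,\delta^2(Z^4-6Z^2+3)+O\bigl(\delta^3(1+Z^6)\bigr).
\]
Consider
\[
I(s):=\partial_1^2P_{T-s}\bigl[f_0(v(s,\cdot))\bigr](0)
=\delta^{-1}\,\mathbb E\Bigl[(Z^2-1)f_0\bigl(\eta(s,\sqrt\delta Z)\,\kappa(s,\sqrt\delta Z')\bigr)\Bigr].
\]
Expand $f_0$ about $\eta(T,0)\kappa(s,\sqrt\delta Z')$, which is independent of $Z$. The terms of order zero and one vanish, because
\[
\mathbb E[Z^2-1]=0,\qquad\mathbb E\bigl[(Z^2-1)\eta(s,\sqrt\delta Z)\bigr]=\delta\,\partial_1^2\eta(T,0)=0.
\]
Since $\mathbb E[(Z^2-1)(Z^4-6Z^2+3)^2]=192$, we obtain
\[
I(s)=96\,c^2\kappa(T,0)^2f_0''(v_*)\,\delta^3+o(\delta^3).
\]
Thus $I>0$ on some interval $(s_0,T)$ with $s_0>0$.

Take a smooth $\chi\ge0$, $\chi\not\equiv0$, with compact support in this interval. Let $u$ solve $u_t=\Delta u+\varepsilon\chi(t)f_0(u)$ with $u(s_0,\cdot)=v(s_0,\cdot)$. Duhamel's formula gives
\[
\partial_1^2u(T,0)=\varepsilon\int_{s_0}^T\chi(s)I(s)\,ds+O(\varepsilon^2)>0
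\]
for small $\varepsilon>0$. As $u$ is even in $x_1$, we have $u(T,0)<u(T,\pm r\nu)$ for some $r>0$. By continuous dependence, these inequalities persist when $v(s_0,\cdot)$ is replaced by $P_{s_0}\varphi$, for a suitable $\varphi$. This proves (ii) with $\gamma=\varepsilon\chi$ and $u_0=\varphi$.
\end{proof}

\end{document}
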